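\documentclass[10pt]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\title{Rapid Mixing of Determinant Quantum Monte Carlo\\ for the Half-Filled Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
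We prove that determinant quantum Monte Carlo, introduced by Blankenbecler, Scalapino and Sugar in 1981, mixes in polynomial time for the half-filled repulsive Hubbard model on every bipartite graph, at every temperature and interaction strength. The theorem concerns a standard implementation: the spin-rotation-invariant decoupling, four-valued auxiliary fields, and Metropolis updates of one field at a time, in random or sequential order. With $N$ fields, the random-order chain has spectral gap $\Omega(N^{-3})$, uniformly in the parameters of the model. The method also covers ground-state projection and variational Monte Carlo for Gutzwiller-projected Fermi seas.

Polynomial-time classical algorithms for sign-free Hubbard models were found very recently. Their existence does not imply that this chain is fast: we show that a Zeeman field keeps the model sign-free and can make the chain exponentially slow. Our proof has two steps.
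\begin{itemize}
\item We view the fields as a choice of one vector from each of $N$ blocks and soften this constraint. The Bochner-type inequality of Chen and Liu then bounds variances by an energy on configurations with one empty and one doubled block.
\item Particle--hole symmetry makes these defects exactly balanced under every conditioning. This lets us eliminate them and leaves a Poincar\'e inequality for local moves on the original state space.
\end{itemize}
\end{abstract}

\section{Introduction}

The Hubbard model is the basic model of interacting electrons on a lattice. On $n$ sites, with fermionic annihilation operators $c_{i\sigma}$ and $n_i=c_{i\uparrow}^\dagger c_{i\uparrow}+c_{i\downarrow}^\dagger c_{i\downarrow}$, its Hamiltonian at half filling is
\begin{equation}\label{eq:H}
H=H_0+H_1,\qquad H_0=\sum_{i,j,\sigma}K_{ij}\,c_{i\sigma}^\dagger c_{j\sigma},\qquad H_1=\sum_i\frac{U_i}{2}(n_i-1)^2 .
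\end{equation}
Here $U_i>0$, and the hopping matrix $K$ is Hermitian and \emph{bipartite}: $\Xi K\Xi=-K$ for some diagonal matrix $\Xi$ with entries $\pm1$. Nearest-neighbor hopping on the square, honeycomb and cubic lattices is of this form, with arbitrary bond disorder and magnetic flux.

Much of what is known quantitatively about \eqref{eq:H} comes from determinant quantum Monte Carlo, also called the BSS algorithm \cite{BSS,Hirsch85,White}. It replaces the interaction by classical auxiliary fields and samples them with a Metropolis chain. At half filling the weights are nonnegative, so there is no sign problem. To our knowledge, it has remained open whether the chain converges in polynomial time. There are reasons for doubt. The weight is the square of a real function that changes sign, and its zeros are known to obstruct continuous dynamics \cite{Wynen}. Local updates have also been seen to get stuck at strong coupling \cite{SNS}.

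We answer the question for the spin-rotation-invariant form of the algorithm \cite{Hirsch83,Assaad,ALF}.

\begin{definition}[BSS Chain]\label{def:bss}
A \emph{field rule} is a symmetric probability law $\rho$ of variance $1$, supported on $q<\infty$ points of $[-3,3]$. Fix an inverse temperature $\beta>0$ and an even number $L$ of time slices such that $\Delta:=\beta/L$ satisfies $\lambda_i:=\sqrt{\Delta U_i}\le1$ for all $i$. Put $N:=nL$. A configuration $s$ assigns a value in the support of $\rho$ to each of the $N$ pairs $e=(i,\ell)$. Set
\begin{equation}\label{eq:B}
Y_\ell:=\e^{-\Delta K},\qquad \Theta_\ell:=\diag\bigl(\e^{\ii\lambda_i s_{i,\ell}}\bigr)_{i\le n},\qquad B_s:=Y_L\Theta_L\cdots Y_1\Theta_1,
\end{equation}
and define the \emph{BSS measure} by
\begin{equation}\label{eq:pi}
\pi(s)\propto|\det(I+B_s)|^2\prod_e\rho(s_e).
\end{equation}
The \emph{update} $P_e$ obtains $s'$ from $s$ by giving $s_e$ one of its other $q-1$ values uniformly at random, and accepts with probability $\min\{1,\pi(s')/\pi(s)\}$. A \emph{sweep} applies every $P_e$ once. All chains run on the support of $\pi$.
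\end{definition}

The usual four-valued rule \cite{ALF} gives probability $(3+\sqrt6)/12$ to each of $\pm\sqrt{3-\sqrt6}$ and $(3-\sqrt6)/12$ to each of $\pm\sqrt{3+\sqrt6}$. Let $s^\circ$ be the configuration equal to a fixed value $a$ on the first $L/2$ slices and to $-a$ on the others.

\begin{theorem}[Rapid Mixing of the BSS Chain]\label{thm:main}
For every field rule with $q\ge3$ there is $c>0$, depending only on the rule, such that the following hold for all $n,K,(U_i),\beta,L$ as above.
\begin{enumerate}
\item[(a)] The chain $\frac1N\sum_eP_e$ has spectral gap at least $c/N^3$.
\item[(b)] A sweep in any fixed order has norm at most $1-c/N^4$ on the mean-zero functions in $L^2(\pi)$.
\end{enumerate}
Starting from $s^\circ$, the law of the state is within total variation distance $\eps$ of $\pi$ after $O(N^3\Lambda)$ random updates or $O(N^4\Lambda)$ sweeps, where $\Lambda:=N+n\beta\|K\|+\log(1/\eps)$.
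\end{theorem}

Mixing alone does not make a simulation efficient, because the usual estimators can have infinite variance \cite{ShiZhang}. Our proof shows that averaging an estimator over at most four fields makes it polynomially bounded.

\begin{corollary}[Correlation Functions]\label{cor:obs}
Let $O=O_\uparrow O_\downarrow$, where each $O_\sigma$ is the identity or has the form $c_{i\sigma}c_{j\sigma}^\dagger$, with indices that may depend on $\sigma$. Independent runs of the BSS chain with a fixed rule with $q\ge3$ estimate $\Tr(\e^{-\beta H}O)/\Tr\e^{-\beta H}$ to additive error $\eps$, with probability at least $3/4$. The total number of updates is polynomial in $n$, $1/\eps$, $\beta\|K\|$ and $\max_i\bigl(\beta U_i+(\beta U_i)^{-1}\bigr)$.
\end{corollary}

Linear combinations of these operators include the energy, the double occupancy and the spin correlations $S_i^+S_j^-$. The proof is in Appendix~\ref{app:obs}.

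\begin{remark}
We work in exact arithmetic. The exponents and constants are not optimized and are not meant to predict running times in practice.
\end{remark}

Theorem~\ref{thm:main} depends on the symmetry of the model, on the decoupling, and on the assumption $q\ge3$.

\begin{proposition}[Necessity of the Hypotheses]\label{prop:sharp}
In each of the following cases the weights are nonnegative, and single-field updates in random order fail to mix rapidly.
\begin{enumerate}
\item[(a)] Fix a field rule, $\Delta$, and $0<U\le1/\Delta$. On two sites there is a hopping amplitude such that, for each even $L$, adding a suitable Zeeman field of bounded strength makes the gap $\e^{-\Omega(L)}$.
\item[(b)] With Hirsch's real spin decoupling \cite{Hirsch83}, the gap on one site is $O(\e^{-\beta U/2})$.
\item[(c)] With $q=2$, the chain of Definition~\ref{def:bss} can be reducible.
\end{enumerate}
\end{proposition}

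Part (b) is the simplest case of the sticking observed in \cite{SNS}. The proofs are in Appendix~\ref{app:sharp}.

\subsection{Local Dynamics for Balanced Log-Concave Measures}

Theorem~\ref{thm:main} comes from a general statement about log-concave weights. Let $\cU=\cU_1\sqcup\dots\sqcup\cU_N$ be a finite set divided into blocks, and let $w\ge0$ be a weight on its $N$-element subsets. We call $w$ \emph{log-concave} if $g_w(x):=\sum_Sw(S)\prod_{u\in S}x_u$ is log-concave on the positive orthant. A \emph{transversal} is a set with one element from each block. Assume that the total weight $Z$ of the transversals is positive, and let $\pi(s):=w(s)/Z$ be their law.

\begin{definition}[Local Balance]\label{def:balance}
For $e\ne f$, let $\tau$ consist of one element from each block other than $\cU_e$ and $\cU_f$. Put
\[
\alpha_e(\tau):=\sum_{\{u,v\}\subseteq\cU_e,\ u\ne v}w(\tau+u+v),\qquad
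W(\tau):=\sum_{u\in\cU_e,\,v\in\cU_f}w(\tau+u+v),
\]
and define $\alpha_f(\tau)$ in the same way. The weight $w$ is \emph{locally balanced} if $\alpha_e(\tau)=\alpha_f(\tau)$ for all $e,f,\tau$.
\end{definition}

For $T\subseteq[N]$, let $E_TF$ be the conditional expectation of $F$ under $\pi$ given the choices in the blocks outside $T$. Then $V_T(F):=\|F-E_TF\|_\pi^2$ is the Dirichlet form of resampling $T$.

\begin{theorem}[Poincar\'e Inequality under Local Balance]\label{thm:general}
If $w$ is log-concave and locally balanced, then every real function $F$ on transversals satisfies
\[
\Var_\pi(F)\le\sum_{1\le|T|\le3}|T|!\;V_T(F).
\]
\end{theorem}

Appendix~\ref{app:applications} gives three further applications.
\begin{itemize}
\item \textbf{Ground states and continuous fields.} The same bounds hold for the projector version of the algorithm. The gap bound also holds for heat-bath updates of Gaussian fields.
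\item \textbf{Two-valued fields.} For $q=2$, allowing pair flips restores a gap of $\Omega(N^{-3})$.
\item \textbf{Variational Monte Carlo.} The spin-exchange chain for a Gutzwiller-projected, half-filled, bipartite Fermi sea \cite{Gros} has gap $\Omega(n^{-3})$.
\end{itemize}

\subsection{Connections with Previous Notions}

\paragraph{Soft intersections and external fields.}
Our starting point is the method by which Chen and Liu \cite{CL} count common bases of two matroids. They replace a hard constraint by a penalty and prove a Poincar\'e inequality for the result through an integrated Bochner identity; see \cite{BCDP} for an earlier discrete Bochner method. They then use convex programming to find external fields under which surplus and deficit at each element are about equally likely. Local balance asks for such an equality after every conditioning. In general no external fields achieve this. For the BSS measure, explicit ones do.

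Our passage back to the hard constraint follows the plan of \cite[Appendix C]{CL}, which treats common independent sets of all sizes by extending a test function to infeasible sets. That comparison uses deletions, which are unavailable for transversals. Local balance takes their place.

\paragraph{Averaging Green's functions.}
Bounding a Green's function by averaging over the fields at its two endpoints is familiar from localization theory \cite{AM}. Other remedies for infinite variance appear in \cite{ShiZhang,ABCO}.

\subsection{Prior Work}

\paragraph{Algorithms for Hubbard models.}
A polynomial-time classical algorithm for weak coupling is given in \cite{Weak}. Rayudu, Misawa, Zhao and Takahashi \cite{RMZT} give a quantum algorithm for the ground energy of \eqref{eq:H} at any coupling. The works closest to ours appeared shortly after \cite{CL}. Rayudu, Takahashi, Parekh and Zhao \cite{RTPZ} obtain efficient classical simulation of Hubbard models with Kramers symmetry, and Yang et al.\ \cite{Yang} obtain classical ground-energy algorithms for a related class. We therefore make no claim of novelty for the classical tractability of \eqref{eq:H}.

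Our contribution is the guarantee for the unmodified BSS chain, which has no worm moves, defect states or learned weights. We know of no earlier such guarantee at arbitrary coupling and temperature. It cannot follow from Kramers symmetry alone, since the examples in Proposition~\ref{prop:sharp} have that symmetry after a particle--hole transformation of one spin species.

\paragraph{Mixing of quantum Monte Carlo.}
Rapid mixing is known for path-integral chains of some stoquastic spin systems, including one-dimensional systems \cite{CH} and XY models with operator-loop updates \cite{RT}. Those weights are products of local factors, whereas \eqref{eq:pi} couples all fields. Our deduction of the sweep bound is an argument of the kind used in \cite{GM}.

\section{Technical Overview}

\subsection{From Soft Constraints to Local Moves}
Penalize repeated use of a block by a factor $t$, and apply the inequality of \cite{CL}. As $t\to0$, the rate of leaving a penalized state grows like $1/t$. Such states therefore survive in the Dirichlet form although their probability vanishes. The limit bounds $\Var_\pi(F)$ by the energy of a walk that empties one block and may then double another. We are free to extend $F$ to these extra states.

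If block $e$ is doubled and block $f$ is empty, we use the value $E_{\{e,f\}}F$. This is only useful when the transversals being averaged are at least as heavy as the defect. Log-concavity bounds the product $\alpha_e\alpha_f$ in terms of $W$, but one factor could still be exponentially larger than $W$. Local balance rules this out. The remaining energy compares two defects with the same empty block, so only three blocks are involved.

\subsection{Application to the Hubbard Model}
We write $\det(I+B_s)$ as an $N\times N$ determinant in which each column depends on one field. Defect weights are then squared off-diagonal cofactors. Particle--hole symmetry implies that the cofactors at $(e,f)$ and $(f,e)$ have equal moduli, for every configuration. After the columns are rescaled, this is local balance.

Finally, the determinant is affine in each phase $\e^{\ii\lambda_is_e}$, so it can be small at only one value of $s_e$. When $q\ge3$, any two conditional laws of $s_e$ therefore share a likely value. This lets us simulate three-field moves by single-field moves at constant cost.

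\section{Preliminaries}

\subsection{Notation and Markov Chains}
We write $S+u$ and $S-u$ for adding and removing an element, $\one_S$ for an indicator vector, and $\adj$ for the adjugate. Conditional expectations given null events are set to zero. Each $E_T$ is an orthogonal projection in $L^2(\pi)$, so
\begin{equation}\label{eq:proj}
\|E_TF-E_{T'}F\|_\pi^2\le V_{T'}(F)\qquad(T\subseteq T').
\end{equation}
Writing a variance as a sum over unordered pairs gives
\begin{equation}\label{eq:minform}
V_T(F)\le\sum_{\{s,s'\}:\ s=s'\text{ outside }T}\min\{\pi(s),\pi(s')\}\,(F(s)-F(s'))^2 .
\end{equation}
The spectral gap of a reversible chain $P$ is the infimum of $\langle F,(I-P)F\rangle_\pi/\Var_\pi(F)$ over nonconstant $F$. Suppose $m$ kernels preserve $\pi$ and each has norm at most $1-\gamma$ on mean-zero functions. Applying them from a state $s$ gives total variation error at most $\pi(s)^{-1/2}(1-\gamma)^m$.

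\subsection{The Curvature Criterion}
We use two results of \cite{CL}. The first is their main Poincar\'e inequality with curvatures $(\eta,\kappa)=(0,1)$, in unnormalized form.

\begin{theorem}[{\cite[Section 1.2]{CL}}]\label{thm:CL}
Let $\mu,\nu:2^{\cU}\to\mathbb R_{\ge0}$ have the same nonempty, downward closed support $\Omega$. Suppose that for every $S\in\Omega$ the matrices
\begin{align*}
C_S^+(u,v)&:=\frac{\mu(S+u)\mu(S+v)}{\mu(S)^2}-\one[u\ne v]\,\frac{\mu(S+u+v)}{\mu(S)}&&(u,v\notin S),\\
C_S^-(u,v)&:=\frac{\nu(S-u)\nu(S-v)}{\nu(S)^2}-\frac{\nu(S\setminus\{u,v\})}{\nu(S)}&&(u,v\in S)
\end{align*}
are positive semidefinite. Then for every $F:2^{\cU}\to\mathbb R$,
\[
\min_{m\in\mathbb R}\sum_S\mu(S)\nu(S)(F(S)-m)^2\le\sum_S\sum_{u\notin S}\mu(S+u)\nu(S)\,(F(S+u)-F(S))^2 .
\]
\end{theorem}

\begin{proposition}[{\cite[Section 1.3]{CL}}]\label{prop:CL}
If $w$ is nonzero and log-concave, then $\mu=\widehat w$, defined by $\widehat w(S):=\sum_{S'\supseteq S}w(S')$, satisfies $C_S^+\succeq0$ for all $S$ in its support.
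\end{proposition}

For vectors $v_u$ spanning $\mathbb C^N$, the \emph{determinantal weight} $w(S)=|\det(v_u)_{u\in S}|^2$ is log-concave. Indeed, $g_w(x)=\det(\sum_ux_uv_uv_u^*)$ by Cauchy--Binet, and $\log\det$ is concave on positive definite matrices.

\subsection{Auxiliary Fields}\label{sec:aux}
We recall why \eqref{eq:pi} represents \eqref{eq:H}. Bipartiteness gives
\begin{equation}\label{eq:pseudo}
Y_\ell^*\,\Xi\,Y_\ell=\Xi
\end{equation}
and $\det Y_\ell=1$. Hence $B_s^*=\Xi B_s^{-1}\Xi$, so $\overline{\det(I+B_s)}=\det(I+B_s)/\det B_s$. Let $\Gamma(B)=\bigoplus_k\bigwedge^kB$ act on the Fock space of one spin species, so that $\Tr\Gamma(B)=\det(I+B)$. The operator
\[
\mathsf T:=\e^{-\Delta H_0}\prod_i\E_{a\sim\rho}\,\e^{\ii\lambda_ia(n_i-1)}
\]
approximates $\e^{-\Delta H}$ (Appendix~\ref{app:obs}). With $\E_\rho$ denoting expectation over independent fields,
\begin{equation}\label{eq:HS}
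\mathsf T^L=\E_\rho\,\frac{\Gamma(B_s)\otimes\Gamma(B_s)}{\det B_s},\qquad \Tr\mathsf T^L=\E_\rho|\det(I+B_s)|^2 .
\end{equation}

\section{Global Mixing via Local Balance}

This section proves Theorem~\ref{thm:general}. Let $\mathcal R_f$ be the family of sets that miss $\cU_f$ and have exactly one element in every other block.

\begin{lemma}\label{lem:soft}
If $w$ is log-concave, then every $F:2^{\cU}\to\mathbb R$ satisfies
\begin{equation}\label{eq:soft}
Z\Var_\pi(F)\le\sum_f\sum_{R\in\mathcal R_f}\sum_{u\notin R}w(R+u)\,(F(R+u)-F(R))^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:dominate}
If $w$ is log-concave and locally balanced, then $2\alpha_e(\tau)\le W(\tau)$ for all $e,f,\tau$.
\end{lemma}

The lemmas are proved in Section~\ref{sec:lemmas}.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We extend $F$ to the other sets in \eqref{eq:soft}. If a set has two elements in $\cU_e$, none in $\cU_f$ and one in each remaining block, give it the value $E_{\{e,f\}}F$ determined by the remaining blocks. For $R\in\mathcal R_f$ and every $e\in[N]$, including $e=f$, put
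\[
d_e(R):=\sum_{u\in\cU_e\setminus R}w(R+u),\qquad y_e(R):=(E_{\{e,f\}}F)(R).
\]
Sets $R$ with $d:=\sum_ed_e=0$ contribute nothing. For the others, define $F(R):=\sum_ed_ey_e/d$. Since $y_f$ is the weighted mean of $F$ over the transversals containing $R$, the contribution of $R$ to \eqref{eq:soft} is
\begin{equation}\label{eq:split}
\sum_{u\in\cU_f}w(R+u)(F(R+u)-y_f)^2+\sum_ed_e\,(y_e-F(R))^2 .
\end{equation}
The first term, summed over $R\in\mathcal R_f$, equals $Z\,V_{\{f\}}(F)$.

For the second term, put $m_{ek}:=(E_{\{e,f,k\}}F)(R)$, which is symmetric in $e$ and $k$. Whenever $d_e+d_k>0$,
\[
\frac{d_ed_k}{d}(y_e-y_k)^2\le\frac{d_ed_k}{d_e+d_k}(y_e-y_k)^2=\min_m\bigl[d_e(y_e-m)^2+d_k(y_k-m)^2\bigr].
\]
Therefore
\begin{equation}\label{eq:pairs}
\sum_ed_e(y_e-F(R))^2=\sum_{e<k}\frac{d_ed_k}{d}(y_e-y_k)^2\le\sum_e\sum_{k\notin\{e,f\}}d_e\,(y_e-m_{ek})^2 .
\end{equation}
The terms with $k=f$ were dropped because $m_{ef}=y_e$.

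Fix $f,e,k$. The number $y_e-m_{ek}$ depends only on the part $\tau$ of $R$ outside $\cU_e\cup\cU_f$. If $e\ne f$, the sum of $d_e(R)$ over the sets $R\in\mathcal R_f$ containing $\tau$ is $2\alpha_e(\tau)$, which is at most $W(\tau)$ by Lemma~\ref{lem:dominate}. If $e=f$, then $\tau=R$. In both cases the sum is at most the total weight of the transversals containing $\tau$. By \eqref{eq:proj},
\[
\sum_{R\in\mathcal R_f}d_e\,(y_e-m_{ek})^2\le Z\,\|E_{\{e,f\}}F-E_{\{e,f,k\}}F\|_\pi^2\le Z\,V_{\{e,f,k\}}(F).
\]
Among the triples $(f,e,k)$ with $k\notin\{e,f\}$, each two-element set $\{e,f,k\}$ arises twice and each three-element set arises six times. Combining \eqref{eq:soft}--\eqref{eq:pairs} proves the theorem.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:soft} and~\ref{lem:dominate}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
Let $b(S)$ be the number of blocks met by $S$. For $r>0$ and $0<t\le1$, define on the support of $\widehat w$
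\[
\mu(S):=r^{|S|}\,\widehat w(S),\qquad \nu(S):=t^{|S|-b(S)} .
\]
The factor $r^{|S|}$ multiplies $C_S^+$ by $r^2$, so $C_S^+\succeq0$ by Proposition~\ref{prop:CL}. On subsets of $S$ the weight $\nu$ is a product over blocks, so $C_S^-$ is block diagonal. Its block for $\cU_e$ is
\[
0\ \text{ if }|S\cap\cU_e|=1,\qquad
\frac{1-t}{t^2}\begin{pmatrix}1&1\\1&1\end{pmatrix}\ \text{ if }|S\cap\cU_e|=2,\qquad
\frac{1-t}{t^2}\,I\ \text{ if }|S\cap\cU_e|\ge3 .
\]
Thus Theorem~\ref{thm:CL} applies. Keeping only transversals shows that its left side is at least $r^NZ\Var_\pi(F)$. On the right side let $t\to0$, which retains the sets $S$ with at most one element per block. Then divide by $r^N$ and let $r\to\infty$, which retains those of size $N-1$. For these sets $\widehat w(S+u)=w(S+u)$, and \eqref{eq:soft} follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dominate}]
Since $g_w$ is multiaffine, for $x,y\ge0$ we have
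\[
p(x,y):=\lim_{r\to\infty}r^{-(N-2)}g_w\bigl(r\one_\tau+x\one_{\cU_e}+y\one_{\cU_f}\bigr)=\alpha_ex^2+Wxy+\alpha_fy^2 .
\]
The midpoint inequality for a log-concave function extends to the closed orthant and passes to limits. Hence $p(\frac12,\frac12)^2\ge p(1,0)\,p(0,1)$. With $\alpha_e=\alpha_f$ this reads $(2\alpha_e+W)/4\ge\alpha_e$.
\end{proof}

\section{Determinant Quantum Monte Carlo at Half Filling}

We work in slightly greater generality than Definition~\ref{def:bss}. Let $Y_1,\dots,Y_L$ be any matrices satisfying \eqref{eq:pseudo}, let $\rho$ be any finitely supported law on $\mathbb R$, and define $B_s$ and $\pi$ as before. Write $V_e$ and $E_e$ for $V_{\{e\}}$ and $E_{\{e\}}$.

\begin{theorem}\label{thm:single}
Assume $0<\lambda_i\le1$ and $\E_{a\sim\rho}\,a^2\le1$. Suppose there are sets $J_1,J_2,J_3\subseteq[-3,3]$, at mutual distance at least $d>0$, with $\rho(J_j)\ge p>0$. Put $\kappa:=p\,(1+176/d)^{-2}$. Then for every $F$,
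\begin{equation}\label{eq:single}
\Var_\pi(F)\le36\,\kappa^{-6}N^2\sum_eV_e(F).
\end{equation}
\end{theorem}

\subsection{Local Balance from Particle--Hole Symmetry}

Let $M$ be the $L\times L$ block matrix with $M_{\ell+1,\ell}=Y_\ell$ for $\ell<L$, with $M_{1,L}=-Y_L$, and with all other blocks zero. For $z\in\mathbb C^N$ put
\[
A(z):=I-M\diag(z),\qquad D(z):=\det A(z).
\]
Column $e$ of $A$ is $\one_e-z_eM_e$, where $M_e$ is column $e$ of $M$. So $D$ is multiaffine, and $D(0)=1$.

We identify a configuration $s$ with the point $z_{i,\ell}=\e^{\ii\lambda_is_{i,\ell}}$. The submatrix of $A$ on slices $2,\dots,L$ is unipotent, and its Schur complement is $I+B_s$. Consequently
\begin{equation}\label{eq:schur}
D=\det(I+B_s),\qquad \adj(A)_{(i,1),(j,1)}=\adj(I+B_s)_{ij}.
\end{equation}
The second identity follows by block inversion where $D\ne0$, and everywhere else by continuity in $z$.

The next lemma is a form of the usual particle--hole relation for the Green's function $A^{-1}$.

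\begin{lemma}\label{lem:recip}
Let $e\ne f$ and $|z_k|=1$ for all $k$. Define
\[
X_{ef}:=\bigl|\det\bigl(\one_e,\,M_e,\,(\one_k-z_kM_k)_{k\ne e,f}\bigr)\bigr| .
\]
Then $X_{ef}=|\adj(A)_{fe}|$ and $X_{ef}=X_{fe}$.
\end{lemma}

\begin{proof}
The entry $\adj(A)_{fe}$ is the determinant of $A$ with column $f$ replaced by $\one_e$. Subtracting this new column from column $e$ leaves $-z_eM_e$ there, which proves the first claim.

Extend $\Xi$ to all slices. By \eqref{eq:pseudo}, the matrix $Q:=M\diag(z)$ satisfies $Q^*=\Xi Q^{-1}\Xi$. If $D(z)\neq0$, then $G:=(I-Q)^{-1}$ satisfies
\[
G^*=\Xi\,(I-Q^{-1})^{-1}\,\Xi=\Xi\,(I-G)\,\Xi .
\]
Thus $|G_{fe}|=|G_{ef}|$, and multiplying by $|D|$ gives the second claim. The nonzero polynomial $D$ is nonzero on a dense subset of the torus, so continuity covers the remaining $z$.
\end{proof}

For $e=(i,\ell)$ write $z_e(a):=\e^{\ii\lambda_ia}$, and let
\[
\delta_e^2:=\sum_{a<a'}\rho(a)\rho(a')\,|z_e(a)-z_e(a')|^2=1-|\E_\rho z_e|^2
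\]
be the variance of this phase. Let $\cU_e$ consist of the pairs $(e,a)$ with $\rho(a)>0$.

\begin{lemma}\label{lem:balanced}
Suppose $\delta_e>0$ for all $e$. The determinantal weight of the vectors
\[
v_{e,a}:=\bigl(\rho(a)/\delta_e\bigr)^{1/2}\bigl(\one_e-z_e(a)M_e\bigr)
\]
is locally balanced, and its law on transversals is $\pi$.
\end{lemma}

\begin{proof}
A transversal $s$ has weight $|D|^2\prod_e\rho(s_e)/\delta_e$, which is proportional to \eqref{eq:pi}. These weights are not all zero, because $D$ is a nonzero multiaffine polynomial and each phase takes at least two values. Moreover,
\[
(\one_e-zM_e)\wedge(\one_e-z'M_e)=(z-z')\,\one_e\wedge M_e .
\]
For $e,f,\tau$ as in Definition~\ref{def:balance}, put $c_\tau:=\prod_{k\ne e,f}\rho(\tau_k)/\delta_k$. The definition of $\delta_e$ gives
\begin{equation}\label{eq:alpha}
\alpha_e(\tau)=c_\tau X_{ef}^2 .
\end{equation}
This is symmetric in $e$ and $f$ by Lemma~\ref{lem:recip}.
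\end{proof}

The factors $1/\delta_e$ are the external fields that balance the defects. They do not change $\pi$ and play no part in the algorithm.

\subsection{From Three Fields to One}

\begin{lemma}\label{lem:overlap}
Under the hypotheses of Theorem~\ref{thm:single}, any two conditional laws of $s_e$ given all other fields have total variation distance at most $1-\kappa$.
\end{lemma}

\begin{proof}
Let $e=(i,\ell)$ and $\lambda=\lambda_i$. Since $D$ is affine in $z_e$, a conditional law is either $\rho$ itself or has density
\[
|z_e(a)-\zeta|^2\big/\,\E_\rho|z_e-\zeta|^2
\]
with respect to $\rho$, for some $\zeta\in\mathbb C$. Since $\sin x\ge x/22$ on $[0,3]$,
\begin{equation}\label{eq:chord}
|z_e(a)-z_e(a')|\ge\lambda|a-a'|/22\qquad(a,a'\in[-3,3]).
\end{equation}
So at least two of the three sets $z_e(J_j)$ are at distance at least $\lambda d/44$ from $\zeta$. For $a$ in either corresponding $J_j$, the triangle inequality in $L^2(\rho)$ gives
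\[
\bigl(\E_\rho|z_e-\zeta|^2\bigr)^{1/2}\le|z_e(a)-\zeta|+\lambda(1+|a|)\le(1+176/d)\,|z_e(a)-\zeta| .
\]
Every conditional density is therefore at least $(1+176/d)^{-2}$ on two of the three sets. Any two such densities satisfy this bound on a common set, which has mass at least $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
We first show that
\begin{equation}\label{eq:three}
V_T(F)\le12\,\kappa^{-6}\sum_{e\in T}V_e(F)\qquad(|T|\le3).
\end{equation}
Condition on the fields outside $T$, and subtract the conditional mean from $F$. Let $P:=\prod_{e\in T}E_e$ be the kernel that resamples the fields of $T$ one after another. Couple two copies optimally at each step. By Lemma~\ref{lem:overlap}, they agree at the end with probability at least $\kappa^3$, whatever their starting states.

Thus $P$ contracts the oscillation $\max F-\min F$ by a factor $1-\kappa^3$. So does $PP^*$, because $P^*$ is a Markov kernel. As $PP^*$ is self-adjoint, its norm on mean-zero functions is at most $1-\kappa^3$. Hence $\|PF\|\le(1-\kappa^3/2)\|F\|$. Telescoping the product gives
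\[
\tfrac12\kappa^3\|F\|\le\|F-PF\|\le\sum_{e\in T}\|F-E_eF\| .
\]
Squaring and averaging over the conditioning proves \eqref{eq:three}.

By \eqref{eq:chord} we have $\delta_e>0$, so Lemma~\ref{lem:balanced} and Theorem~\ref{thm:general} apply. For each $e$,
\[
\sum_{T\ni e,\ |T|\le3}|T|!=1+2(N-1)+3(N-1)(N-2)\le3N^2 .
\]
Together with \eqref{eq:three}, this gives \eqref{eq:single}.
\end{proof}

\subsection{Wrapping Up}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:single} with three points of the support of $\rho$. Put $\mathcal L_e:=I-P_e$. The right side of \eqref{eq:minform} for $T=\{e\}$ equals $(q-1)\langle F,\mathcal L_eF\rangle_\pi$. Hence
\begin{equation}\label{eq:metro}
\Var_\pi(F)\le CN^2\sum_e\langle F,\mathcal L_eF\rangle_\pi,\qquad C:=36(q-1)\kappa^{-6}.
\end{equation}
This proves (a).

\paragraph{Negative eigenvalues.}
Fix all fields but $s_e$, and let $\pi_a,F_a$ be the values at $s_e=a$. Then
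\[
\sum_{a<a'}\min\{\pi_a,\pi_{a'}\}(F_a-F_{a'})^2=\int_0^\infty\sum_{\substack{a<a'\\ \pi_a,\pi_{a'}>x}}(F_a-F_{a'})^2\,dx\le q\sum_a\pi_aF_a^2 .
\]
So $0\preceq\mathcal L_e\preceq\frac q{q-1}I\preceq\frac32I$. In particular, the chain in (a) has no eigenvalue below $-1/2$.

\paragraph{Sweeps.}
Number the fields in any order. Let $F_0=F$ have mean zero, and put $F_j:=P_jF_{j-1}$ and $a_j:=\|\mathcal L_j^{1/2}F_{j-1}\|_\pi$. The bound on $\mathcal L_j$ gives
\[
\|F_{j-1}\|_\pi^2-\|F_j\|_\pi^2=\langle F_{j-1},\mathcal L_j(2I-\mathcal L_j)F_{j-1}\rangle_\pi\ge\tfrac12a_j^2,
\qquad \|F_j-F_{j-1}\|_\pi\le\sqrt{3/2}\;a_j .
\]
It follows that $\|\mathcal L_j^{1/2}F\|_\pi\le a_j+\sqrt{3/2}\,\|F-F_{j-1}\|_\pi\le\frac32\sum_ka_k$. By \eqref{eq:metro} and Cauchy--Schwarz,
\[
\|F\|_\pi^2\le\tfrac94CN^4\sum_ka_k^2\le\tfrac92CN^4\bigl(\|F\|_\pi^2-\|F_N\|_\pi^2\bigr).
\]
This proves (b) with $c=1/(9C)$.

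\paragraph{The starting state.}
At $s^\circ$ we have $\Theta_{L+1-\ell}=\Theta_\ell^*$. With $Y=\e^{-\Delta K}$ and $Q:=Y^{1/2}\Theta_{L/2}Y\cdots Y\Theta_1Y^{1/2}$, this gives $Y^{-1/2}B_{s^\circ}Y^{1/2}=Q^*Q$. Hence $\det(I+B_{s^\circ})\ge1$. Every configuration satisfies $|\det(I+B_s)|\le(1+\e^{\beta\|K\|})^n$. With $\rho_{\min}$ the least positive mass of $\rho$,
\[
\log\frac1{\pi(s^\circ)}\le N\log\frac1{\rho_{\min}}+2n(1+\beta\|K\|).
\]
The mixing bounds follow.
\end{proof}

\appendix

\section{Deferred Proofs}

\subsection{Correlation Functions}\label{app:obs}

\begin{proof}[Proof of Corollary~\ref{cor:obs}]
We bound the discretization error and then construct a bounded unbiased estimator.

\paragraph{Discretization.}
Put $h:=\|H_0\|+\|H_1\|$ and suppose $L\ge2\beta h+\beta^2h^2$. For $m\in\{0,\pm1\}$, Taylor expansion gives $\E_\rho\,\e^{\ii\lambda_iam}=\e^{-\lambda_i^2m^2/2}(1+O(\lambda_i^4))$. Since $\sum_i\lambda_i^2\le2\Delta h\le1$, we get $\mathsf T=\e^{-\Delta H}(I+\mathsf R)$ with $\|\mathsf R\|=O(\Delta^2h^2)$. Expand $\mathsf T^L$ and apply H\"older's inequality, placing each factor $\e^{-\Delta H}$ in the Schatten $L$-norm. This gives the trace-norm bound
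\[
\|\mathsf T^L-\e^{-\beta H}\|_1\le\bigl((1+\|\mathsf R\|)^L-1\bigr)\Tr\e^{-\beta H}=O(\beta^2h^2/L)\,\Tr\e^{-\beta H}.
\]
The observable has norm at most $1$. For a suitable even $L=O((1+\beta h)^2/\eps)$, it therefore suffices to estimate $\Tr(\mathsf T^LO)/\Tr\mathsf T^L$ to error $\eps/2$.

\paragraph{The estimator.}
Differentiating $\Tr\Gamma(B)=\det(I+B)$ gives $\Tr(\Gamma(B)c_ic_j^\dagger)=\adj(I+B)_{ij}$. By \eqref{eq:HS} and \eqref{eq:schur},
\[
\Tr(\mathsf T^LO)=\E_\rho\bigl[g_\uparrow g_\downarrow/\det B_s\bigr],
\]
where each $g_\sigma$ is $D$ or an entry of $\adj(A)$, and $|\det B_s|=1$. Let $T$ be the set of at most four indices of these entries. Let $\E^T$ average the fields in $T$ according to $\rho$, and put $\delta:=\min_e\delta_e\le1$. We claim that
\begin{equation}\label{eq:apriori}
\E^T|g_\sigma|^2\le\delta^{-2}\,\E^T|D|^2 .
\end{equation}
This is clear when $g_\sigma=D$. For $e\ne f$ we have $W(\tau)=c_\tau\E^{\{e,f\}}|D|^2/(\delta_e\delta_f)$. So Lemmas~\ref{lem:dominate} and~\ref{lem:recip} and \eqref{eq:alpha} give
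\[
|\adj(A)_{fe}|^2\le\frac{\E^{\{e,f\}}|D|^2}{2\delta_e\delta_f}.
\]
For a diagonal entry write $D=x+yz_e$, where $x=\adj(A)_{ee}$. Then $\E^{\{e\}}|D|^2=\E^{\{e\}}|x\overline{z_e}+y|^2\ge\delta_e^2|x|^2$. Averaging over the rest of $T$ proves \eqref{eq:apriori}.

Define
\[
\widehat O(s):=\frac{\E^T[g_\uparrow g_\downarrow/\det B_s]}{\E^T|D|^2}.
\]
By \eqref{eq:apriori} and Cauchy--Schwarz, $|\widehat O|\le\delta^{-2}$, and the numerator vanishes whenever the denominator does. Hence $\E_\pi\widehat O=\Tr(\mathsf T^LO)/\Tr\mathsf T^L$. By \eqref{eq:chord}, $\delta^2\ge\min_i\beta U_i/(484L)$. Average $\widehat O$ over $O(\delta^{-4}\eps^{-2})$ independent runs, each with total variation error at most $\eps\delta^2/8$. Chebyshev's inequality and Theorem~\ref{thm:main} complete the proof.
\end{proof}

\subsection{Necessity of the Hypotheses}\label{app:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
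(a) The Zeeman term $h\sum_i(c_{i\uparrow}^\dagger c_{i\uparrow}-c_{i\downarrow}^\dagger c_{i\downarrow})$ replaces the two copies of $\Gamma(B_s)$ in \eqref{eq:HS} by $\Gamma(yB_s)$ and $\Gamma(y^{-1}B_s)$, where $y=\e^{-\beta h}$. As in Section~\ref{sec:aux}, the determinant weight becomes $y^{-n}|\det(I+yB_s)|^2\ge0$.

Take $n=2$ and $K_{12}=K_{21}=-t$. Put $\xi_\ell:=(z_{1,\ell}+z_{2,\ell})/2$ and $m^2:=\E_\rho|\xi_1|^2$. Since $|\xi_1|$ is not constant, we can fix $t>0$ so large that
\[
r:=\bigl(\E_\rho|\xi_1|+3\e^{-\Delta t}\bigr)/m<1 .
\]
Let $Y=\e^{-\Delta K}$ and $Q_\ell:=Y^{1/2}\Theta_\ell Y^{1/2}$. In the eigenbasis of $Y$, one diagonal entry of $Q_\ell$ is $\e^{\Delta t}\xi_\ell$ and the other three entries have modulus at most $1$. Hence
\[
\E_\rho|\Tr B_s|\le2\prod_\ell\E_\rho\|Q_\ell\|\le2(\e^{\Delta t}mr)^L .
\]
The matrix $\E_\rho[Q_1\otimes\overline{Q_1}]$ is Hermitian, by the symmetry of $\rho$, and has a diagonal entry $\e^{2\Delta t}m^2$. Its $L$th power has trace $\E_\rho|\Tr B_s|^2$. As $L$ is even, this trace is at least $(\e^{\Delta t}m)^{2L}$.

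Choose $y$ so that $X:=y\Tr B_s$ has $\E_\rho|X|^2=1$. Then $\E_\rho|X|\le2r^L$ and $\frac12\e^{-\beta t}\le y\le r^L$, so $h$ is bounded. Since $\det(I+yB_s)=1+X+y^2\det B_s$, its mean square is $2+o(1)$. The set $\mathcal A:=\{|X|\le1\}$ contributes $1+o(1)$, so $\pi(\mathcal A)\to1/2$.

On $\mathcal A$, the density of $\pi$ with respect to $\rho^{\otimes N}$ is bounded. Neighboring states have comparable $\rho^{\otimes N}$-mass. So the stationary flow out of $\mathcal A$ is $O(\rho^{\otimes N}(\mathcal A^c))$, which is $O(r^L)$ by Markov's inequality. The test function $\one_{\mathcal A}$ gives the claim.

(b) Here $K=0$, $s_\ell=\pm1$ and $\cosh\lambda=\e^{\Delta U/2}$. With $m=\sum_\ell s_\ell$, the weight is $(1+\e^{\lambda m})(1+\e^{-\lambda m})$. The total weight is $2^L(2+2\e^{\beta U/2})$, so $\pi(m=0)\le2\e^{-\beta U/2}$. The events $m>0$ and $m<0$ are equally likely. Since $L$ is even, every move out of the first ends at $m=0$. Its indicator gives the bound.

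(c) Take one site, $K=0$, $\lambda=\pi/(2j)$ with an integer $j\ge2$, and $L\ge2j+2$. The weight $|1+\e^{\ii\lambda m}|^2$ vanishes at $m=2j$ and is positive at $m=2j\pm2$. One flip changes $m$ by $2$, so the chain cannot cross $m=2j$.
\end{proof}

\section{Applications}\label{app:applications}

\subsection{Ground States and Continuous Fields}

Theorem~\ref{thm:single} uses only \eqref{eq:pseudo}. It therefore also covers checkerboard approximations of $\e^{-\Delta K}$, which are products of exponentials of bipartite Hermitian matrices. Because its constant is uniform, it passes to limits as well.

Let $K'$ be an invertible bipartite Hermitian matrix. Let the columns of $\Phi\in\mathbb C^{n\times n/2}$ be orthonormal eigenvectors for its negative eigenvalues. The \emph{projector} version of the algorithm, with trial state $\Phi$, replaces $\det(I+B_s)$ by $\det(\Phi^*B_s\Phi)$.

\begin{corollary}
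Parts (a) and (b) of Theorem~\ref{thm:main} hold for the projector version, provided its weights are not all zero.
\end{corollary}

\begin{proof}
Replace $Y_L$ by $\e^{-rK'}Y_L$, which still satisfies \eqref{eq:pseudo}. In an eigenbasis of $K'$, divide the rows of $I+\e^{-rK'}B_s$ belonging to negative eigenvalues by the corresponding eigenvalues of $\e^{-rK'}$. As $r\to\infty$, the resulting determinant tends to $\det(\Phi^*B_s\Phi)$. Both sides of \eqref{eq:metro} are continuous in $\pi$, so that inequality holds in the limit. The proofs of (a) and (b) use nothing else about $\pi$.
\end{proof}

\begin{corollary}
If $\rho$ is the standard Gaussian law and $0<\lambda_i\le1$, then \eqref{eq:single} holds on $L^2(\pi)$ with an absolute constant $\kappa>0$. Thus resampling a uniformly random field has gap $\Omega(N^{-3})$.
\end{corollary}

\begin{proof}
Clip each field to $[-j,j]$ and round it toward zero to a multiple of $2^{-j}$. For $j\ge3$, Theorem~\ref{thm:single} applies with the sets $[-3,-1]$, $[-\frac12,\frac12]$, $[1,3]$, and with $d=1/2$, $p=0.15$. For bounded continuous $F$, both sides of \eqref{eq:single} converge as $j\to\infty$ by dominated convergence. Such functions are dense in $L^2(\pi)$, and both sides are continuous on that space.
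\end{proof}

\subsection{Two-Valued Fields}

Suppose $N\ge2$ and every block has two elements. The \emph{pair-flip chain} proposes, with equal probabilities, to flip a uniformly random coordinate or a uniformly random pair. It accepts by the Metropolis rule.

\begin{corollary}\label{cor:binary}
For every locally balanced determinantal weight with blocks of size two and $Z>0$, the pair-flip chain has gap $\Omega(N^{-3})$.
\end{corollary}

By Lemma~\ref{lem:balanced}, this includes the two-valued BSS measure, also with Hirsch's exact choice $\cos\lambda_i=\e^{-\Delta U_i/2}$ \cite{Hirsch83}.

\begin{proof}
Let $\mathcal M_j$ be the sum of $\min\{\pi(s),\pi(s')\}(F(s)-F(s'))^2$ over unordered pairs at Hamming distance $j$. Theorem~\ref{thm:general} and \eqref{eq:minform} give
\[
\Var_\pi(F)=O(N^2\mathcal M_1+N\mathcal M_2+\mathcal M_3).
\]
The Dirichlet form of the chain is $\mathcal M_1/(2N)+\mathcal M_2/(N(N-1))$, so it remains to bound $\mathcal M_3$.

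Let $s,s'$ have positive weight and differ in three coordinates. Modulo the span of their common vectors, express the other three vectors of $s'$ in the basis formed by those of $s$. Call the resulting $3\times3$ matrix $G$. Flipping a subset $J$ of the three coordinates multiplies $\pi(s)$ by $|\det G_{J,J}|^2$. Local balance gives $|G_{ij}|=|G_{ji}|$.

Let $m$ be the largest value of $|\det G_{J,J}|$ with $|J|\in\{1,2\}$, attained at the state $s''$. If $m\ge1$, then $\pi(s'')\ge\pi(s)$. Otherwise $|G_{ij}|^2=|G_{ij}G_{ji}|\le m^2+m\le2m$ for $i\ne j$, so
\[
|\det G|\le m^3+6m^2+2(2m)^{3/2}\le13m .
\]
In both cases $\pi(s'')\ge\min\{\pi(s),\pi(s')\}/169$. Route the pair $\{s,s'\}$ through $s''$. A pair at distance one is used $O(N^2)$ times, and a pair at distance two is used $O(N)$ times. Hence $\mathcal M_3=O(N^2\mathcal M_1+N\mathcal M_2)$.
\end{proof}

\subsection{Variational Monte Carlo}

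Fill the orbitals $\Phi$ with both spin species and project onto states with one electron per site. In this \emph{Gutzwiller-projected Fermi sea} \cite{Gros}, the set $S$ of sites with spin up has law
\[
\pi(S)\propto|\det\Phi_S\,\det\Phi_{[n]\setminus S}|^2,\qquad|S|=n/2,
\]
where $\Phi_S$ consists of the rows indexed by $S$.

\begin{corollary}
The Metropolis chain for $\pi$ that proposes to exchange the spins at two uniformly random sites has gap $\Omega(n^{-3})$.
\end{corollary}

\begin{proof}
The columns of $\Xi\Phi$ span the positive eigenspace of $K'$, so the matrix $(\Phi\mid\Xi\Phi)$ is unitary. Complementary minors of a unitary matrix have equal moduli. Hence $|\det\Phi_S|=|\det\Phi_{[n]\setminus S}|$, and in particular the weights are not all zero.

Give site $i$ the two vectors $(\Phi_i,0)$ and $(0,\Phi_i)$ in $\mathbb C^{n/2}\oplus\mathbb C^{n/2}$. Their law on transversals is $\pi$. Let $\tau$ divide the sites other than $e,f$ into up sites $S$ and down sites $S'$. Both defect weights vanish unless $|S|=|S'|$. In that case,
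\[
\alpha_e(\tau)=|\det\Phi_{S+e}\,\det\Phi_{S'+e}|^2=|\det\Phi_{S'+f}\,\det\Phi_{S+f}|^2=\alpha_f(\tau).
\]
So Corollary~\ref{cor:binary} applies. The only flips that can be accepted are exchanges of opposite spins.
\end{proof}

\end{document}
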